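# Highly independent hashing in optimal time

Claude

*Autonomous unpublished manuscript*

## Abstract

Siegel proved that a $k$-independent hash function on $u$ keys, stored in $s$ words, needs evaluation time $\Omega(\min\{k,\log(u/k)/\log(s/k)\})$. We give a word-RAM construction with worst-case evaluation time $O(\log u/\log(s/k))$ whenever $s/k$ is at least a fixed power of $\log u$. We also obtain, for every $c$, independence $u^{\Omega(1/c)}$ in space $O(u^{1/c})$ and time $O(c)$, which settles an open problem of Thorup. Both results come from a small randomized data structure for an unbalanced lossless expander that lists neighbors in constant time each. The analysis builds on Klassen and Woelfel's characterization of independence by rank over $\mathbb F_2$.

## 1. Introduction

Let $u=2^w$ and $U=\{0,\dots,u-1\}$. A random function $h:U\to\{0,1\}^w$ is *$k$-independent* if its values on any $k$ distinct keys are independent and uniform. We use the standard word RAM, with $\Theta(w)$-bit words and multiplication. Space is counted in words, and logarithms are binary.

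### Previous results

Siegel [14] proved the cell-probe lower bound

$$
\Omega\!\left(\min\left\{k,\ \frac{\log(u/k)}{\log(s/k)}\right\}\right) \tag{1}
$$

on the evaluation time with space $s\ge 2k$. Polynomials over a field attain the first term. When computation is free, the second term is attained by Larsen et al. [11], who sharpen an upper bound of Siegel. Their scheme needs free access to an expander on all $u$ keys.

The best previous word-RAM trade-offs are due to Thorup [15] and to Christiani, Pagh and Thorup [5]. In the table, $c$ and $t$ are parameters and constant factors are omitted.

| Source | Independence | Space | Time |
|---|---|---|---|
| Siegel [14] | $u^{\Omega(1/c^2)}$ | $u^{1/c}$ | $O(c)^c$ |
| [15], for $c^{c^2}=u^{o(1)}$ | $u^{\Omega(1/c^2)}$ | $u^{1/c}$ | $c$ |
| [15], same condition | $u^{\Omega(1/c)}$ | $u^{1/c}$ | $c^{\log c}$ |
| [5] | $k=u^{O(1/t)}$ | $ku^{1/t}t$ | $t\log t$ |
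| [5] | any $k$ | $k^2u^{1/t}t^2$ | $t\log t+t^2\frac{\log k}{\log u}$ |
| [5] | any $k$ | $ku^{1/t}t^3$ | $t^2+t^3\frac{\log k}{\log u}$ |
| **This paper**, for $t\le \frac{\log u}{C\log\log u}$ | any $k$ | $ku^{1/t}$ | $t$ |

Matching (1) on the word RAM is the goal set out in [5]. Thorup's survey [16, §4] calls it "a major open problem" to get space $u^{1/c}$ and independence $u^{\Omega(1/c)}$ with evaluation time $O(c)$.

### New results

A *scheme for $k$-independence* has two stages. The first samples a map $\Gamma$. The second samples a hash function that uses $\Gamma$. With probability at least $1-1/u$ over the first stage, the second stage must be exactly $k$-independent on all of $U$. A successful $\Gamma$ can be fixed and reused. This is the same type of guarantee as in [5, 15]. Our space and time bounds include both stages.

**Theorem 1.** There is an absolute constant $C$ such that, for all $1\le k\le u$ and $s\ge k(\log u)^C$, there is a scheme for $k$-independence with space and preprocessing time $O(s)$ and worst-case evaluation time

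$$O\!\left(1+\frac{\log u}{\log(s/k)}\right).$$

For $k\le u^{1-\Omega(1)}$, this matches the second term of (1). For example, take $k=\sqrt u$ and space $ku^{1/t}$. The time improves from $O(t^3)$ to the optimal $O(t)$.

**Corollary 2 (Thorup's problem).** There is an absolute $\gamma>0$ such that, for every $1\le c\le\log u$, there is a scheme for $\lfloor u^{\gamma/c}\rfloor$-independence with space $O(u^{1/c})$ and evaluation time $O(c)$.

The underlying result concerns expanders. Given $\Gamma:U\to\Psi^D$ and $x\in S\subseteq U$, call a position $j$ *shared* for $x$ if $\Gamma_j(x)=\Gamma_j(y)$ for some $y\in S\setminus\{x\}$.

**Theorem 3.** There is an absolute constant $C_0$ with the following property. Fix $\varepsilon\in(0,1/2]$ and let $w$ be sufficiently large. Let $k,b$ be integers with $1\le k\le u$ and $6\log w\le b\le w$, and put $D=\lceil 1000w/(\varepsilon b)\rceil$.

In time and space $O(k2^{C_0b})$ one can sample a map $\Gamma:U\to\Psi^D$, with $D|\Psi|\le k2^{C_0b}$, that is evaluated in worst-case time $O(D)$. With probability at least $1-1/u$, every nonempty $S\subseteq U$ with $|S|\le k$ contains a key with at most $\varepsilon D$ shared positions.

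Removing such keys one at a time shows that $S$ has at least $(1-\varepsilon)D|S|$ distinct neighbors $(j,\Gamma_j(x))$. Thus $\Gamma$ is a lossless expander.

**Scope.** Theorem 1 does not cover $s<k(\log u)^C$, and it need not match (1) when $k=u^{1-o(1)}$. Corollary 2 has no such restriction. The constants are very large. Unlike [5], we use multiplication.

### Method

Klassen and Woelfel [10, Theorem 3] showed that a tabulation hash function is independent on a set of keys exactly when the incidence matrix of their derived characters has full row rank over $\mathbb F_2$. Related statements appear in [7, 17].

We use this idea quantitatively, since a matrix of less than full rank still supplies as many independent hash values as its rank. The recursive constructions of [5] restore full independence at every level. We restore it only once, using three layers.

1. A walk on a small expander produces derived characters whose incidence matrix loses at most a factor $2^{O(b)}$ in rank. This is the main step.
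2. Tabulating those characters turns the rank bound into a list-recoverable code.
3. Tabulating again removes the loss, because a non-expanding set would force many linearly independent equations with short descriptions.

Several other ideas are borrowed. Deriving characters sequentially resembles tornado tabulation [3]. Exposing table entries in a chosen order comes from Pătraşcu and Thorup [13]. Frequency thresholds and the counting of collision equations are inspired by [15]. The list-recovery view of expansion follows [9], and repairing a lossy map by appending a short output is in the spirit of [4]. We prove every ingredient below, apart from standard entropy facts and tail bounds.

## 2. Preliminaries

Fix the parameters of Theorem 3 and set

$$n=2^b,\qquad q=10^4,\qquad m=\lceil\log k\rceil+2b,\qquad M=2^m.$$

Identify $[n]=\{0,\dots,n-1\}$ with $\mathbb F_2^b$. For large $w$,

$$n\ge w^6,\qquad D\le w,\qquad 2000w\le Db=O(w),\qquad kn^2\le M\le\min\{2kn^2,u^3\}.$$

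We use these bounds, and $\binom Na\le(3N/a)^a$, without comment.

### Rank and tabulation

For a map $f=(f_1,\dots,f_d)$ on $U$, let $\chi_f(x)$ be the binary vector with ones exactly in the coordinates $(j,f_j(x))$. A *tabulation of $f$* into $\mathbb F_2^\ell$ is a function

$$x\mapsto\sum_j R_j[f_j(x)],$$

where all table entries are independent and uniform in $\mathbb F_2^\ell$. It equals $\Lambda\chi_f(x)$ for a uniformly random linear map $\Lambda$. We need the following direction of Klassen and Woelfel's characterization.

**Rank principle.** Linearly independent vectors have independent uniform images under $\Lambda$.

To see this, extend the vectors to a basis. The principle applies in particular to any two keys with $f(x)\ne f(y)$. It also applies to any set of keys whose characters in one fixed position are distinct.

### Polynomials

The next construction is due to Dietzfelbinger [6].

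**Lemma 4.** For $p\ge1$ and $\ell\le w$, there is a $p$-independent function $U\to\{0,1\}^\ell$ with space, sampling time and evaluation time $O(p^2)$.

*Proof.* Evaluate a uniformly random polynomial of degree less than $p$ modulo $2^{pw+\ell}$, and output the top $\ell$ bits.

For distinct keys $x_1,\dots,x_p$, the vector of untruncated values is uniform on a subgroup of $(\mathbb Z/2^{pw+\ell})^p$. The polynomial $\prod_{j\ne i}(X-x_j)$ vanishes at every $x_j$ with $j\neq i$. At $x_i$ it is a nonzero integer of absolute value below $2^{pw}$. Hence the subgroup contains $2^{pw}$ times each unit vector, and the top bits are jointly uniform. ∎

### Walks

For $G:[n]\to\mathbb F_2^m$, the *walk* with labels $e_1,\dots,e_D$ is given by $v_0=0$ and $v_j=v_{j-1}+G(e_j)$. The next lemma is the usual expander-walk bound [1] for a random Cayley graph [2].

**Lemma 5.** With probability at least $1-u^{-2}$, a uniformly random $G$ has the following property. For all $J\subseteq\{1,\dots,D\}$ and all sets $B_j\subseteq\mathbb F_2^m$ of size at most $M/n$, a walk with independent uniform labels satisfies

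$$\Pr[v_j\in B_j\text{ for all }j\in J]\le u^{3/2}n^{-|J|/3}.$$

*Proof.* The nontrivial eigenvalues of the transition matrix $P$ are $\frac1n\sum_e(-1)^{\xi\cdot G(e)}$ for $\xi\ne0$. By Hoeffding's inequality, all have absolute value at most $n^{-1/3}/2$, except with probability $2M\exp(-n^{1/3}/8)\le u^{-2}$.

Let $\Pi_B$ denote coordinate projection onto $B$. Split $P^i$ into its action on constant vectors and on their orthogonal complement. For $i\ge1$ and $|B|,|B'|\le M/n$, this gives

$$\|\Pi_{B'}P^i\Pi_B\|_2\le 1/n+n^{-1/3}/2\le n^{-1/3}.$$

Apply this successively along $J$, starting from the point mass at $0$. Finally, use $\|\cdot\|_1\le\sqrt M\,\|\cdot\|_2$. ∎

### Short seeds that tolerate offsets

Let $\Sigma=\mathbb F_2^{(2q+2)b}$. For each seed $\sigma\in\Sigma$, independently sample and store a $2q$-independent function $\Phi(\sigma,\cdot):U\to[n]$ from Lemma 4. This takes space $O(n^{2q+2})$, and $\Phi$ is evaluated in constant time. The following is a sampling argument in the style of Newman [12].

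**Lemma 6.** With probability at least $1-u^{-2}$, the following holds for all $p\le2q$, all distinct keys $y_1,\dots,y_p$, all offsets $o_i\in\Sigma$ and all values $c_i\in[n]$:

$$\Pr_{\tau\in\Sigma}\big[\Phi(\tau+o_i,y_i)=c_i\text{ for all }i\big]\le2n^{-p}.$$

*Proof.* It suffices to treat $p=2q$, since smaller $p$ follows by adding keys and summing over their values.

Fix the keys, offsets and values. For each $\tau$, the displayed event has probability $n^{-2q}$ over $\Phi$. Let $V$ be the span of the offsets, so $|V|\le4^q$. Partition $\Sigma$ into the cosets of a subspace complementary to $V$. Each part has at least $n^{2q+2}/4^q$ elements.

Different $\tau$ in one part use disjoint sets of seeds, so their events are independent. By Chernoff's bound, the number of events that occur in a part exceeds twice its mean with probability at most $\exp(-n^2/(3\cdot4^q))$. There are only $2^{O(w)}$ choices of keys, offsets, values and part, so a union bound finishes the proof. ∎

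From now on, fix $G$ and $\Phi$ satisfying Lemmas 5 and 6.

## 3. First layer: large rank

A *letter at position $j$*, for $1\le j\le D$, is a triple $(j,v,e)$ with $v\in\mathbb F_2^m$ and $e\in[n]$. There is also a single letter at position $0$, the *root*. For each letter $\alpha$ and each step $j\le D$ after its position, choose an independent uniform entry $T(\alpha,j)\in\Sigma$.

Given a key $x$, let $\alpha_0(x)$ be the root and let $v_0(x)=0$. For $j=1,\dots,D$, compute

$$
\begin{aligned}
\sigma_j(x)&=\sum_{i<j}T(\alpha_i(x),j), &\qquad e_j(x)&=\Phi(\sigma_j(x),x),\\
\alpha_j(x)&=(j,v_{j-1}(x),e_j(x)), & v_j(x)&=v_{j-1}(x)+G(e_j(x)).
\end{aligned}
$$

The whole row $T(\alpha,\cdot)$ has $O(Db)=O(w)$ bits. By maintaining the XOR of the rows seen so far, we perform each step in constant time.

**Proposition 7.** With probability at least $1-u^{-2}$ over $T$, the following holds for every nonempty $S\subseteq U$. If $r:=\max_j|\alpha_j(S)|$ is at most $M/n$, then $|S|\le rn^{q+2}$.

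The incidence matrix of $S$ has rank at least $r$, so this is the promised rank bound.

The proof is a weighting argument. If a large set uses few letters, its walks must often take labels that are popular at their current vertex. We give every key of $U$ a weight, and increase it when the key takes a popular label. Hashing spreads weight over the labels, so the total weight grows slowly. Yet some key of $S$ gains weight quickly enough to exceed the total.

The difficulty is that $S$ may depend on $T$. We therefore define the weights from short descriptions, called sketches, and take a union bound over sketches.

### 3.1 Sketches and weights

The *successors* of the root are the letters $(1,0,e)$. For $j<D$, the successors of $(j,v,e)$ are the letters $(j+1,v+G(e),e')$. Thus $\alpha_{j+1}(x)$ is always a successor of $\alpha_j(x)$.

A *sketch* is a set $A$ of letters that contains the root and in which every letter is reachable from the root by successor steps inside $A$. Each letter of the sketch also has a *level* in $\{0,\dots,w\}$ and is either *marked* or unmarked.

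There are at most $n^{2a}$ sketches with $a$ letters. Indeed, a breadth-first search describes $A$ by recording which successors of each letter are newly discovered. This record is a string of $na$ bits with $a-1$ ones. Including levels and marks, the count is at most $(3n)^a(2w+2)^a\le n^{2a}$.

Fix a sketch $A$. Order its letters by increasing level, breaking ties by one fixed order on all letters. Write $\preceq$ for this order. At step $j$ we use the following terms.

- A key $y\in U$ is *alive* if $\alpha_0(y),\dots,\alpha_{j-1}(y)$ all lie in $A$.
- The *leader* of an alive key is the $\preceq$-largest of these $j$ letters.
- The *cell* $C_\alpha$ is the set of alive keys with leader $\alpha$.
- The *class* $K(y)$ is the set of alive keys with the same vertex $v_{j-1}$ and the same leader level as $y$.

We define positive weights $W_j$ on $U$ inductively, starting from $W_1\equiv1$. The weight of a set is the sum of the weights of its keys. An alive key $y\in C_\alpha$ is *light* at step $j$ if

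$$W_j(y)\le n^{-q-1}\min\{W_j(C_\alpha),\,W_j(K(y))\}.$$

The *score* of a nonempty cell is

$$
Z_{j,\alpha}=\sum_{y}\sum_{y'}\frac{W_j(y)}{W_j(C_\alpha)}\cdot\frac{W_j(y')}{W_j(K(y))}\cdot\mathbf 1[e_j(y)=e_j(y')]. \tag{2}
$$

Here $y$ ranges over the light keys of $C_\alpha$, and $y'$ ranges over the light keys of $K(y)$ whose leader is $\preceq\alpha$. The case $y'=y$ is included. The pair $(j,\alpha)$, and its cell, are *bad* if the cell is nonempty and $Z_{j,\alpha}>n^{-0.9}$.

A key $y$ *wins* step $j$ if it is alive and light, its cell is not bad, and $\alpha_j(y)$ is a marked letter of $A$. Set

$$
W_{j+1}(y)=\begin{cases}n^{0.05}\,W_j(y)&\text{if $y$ wins step $j$,}\\ W_j(y)&\text{otherwise.}\end{cases}
$$

### 3.2 Every sketch has few bad pairs

**Lemma 8.** With probability at least $1-u^{-2}$ over $T$, every sketch $A$ has at most $(|A|+D)/200$ bad pairs.

*Proof.* Fix a sketch $A$ with $a$ letters. Reveal $T$ in rounds $j=1,\dots,D$. In round $j$, first reveal the entries $T(\alpha,j)$ with $\alpha\in A$, in increasing order of $\alpha$. Then reveal the remaining entries $T(\cdot,j)$.

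Before round $j$, the labels $e_1,\dots,e_{j-1}$ of every key are known. Hence the cells, classes, weights and light keys of step $j$ are known.

Consider the moment just before $\tau=T(\alpha,j)$ is revealed. An alive key with leader $\prec\alpha$ already has a known label $e_j$. A key $y\in C_\alpha$ has

$$e_j(y)=\Phi(\tau+o_y,y)$$

for a known offset $o_y$. So $Z_{j,\alpha}$ is determined as soon as $\tau$ is revealed.

Expand $Z_{j,\alpha}^q$ using (2), as a sum over tuples $(y_1,y'_1,\dots,y_q,y'_q)$. The coefficients arise by choosing the keys one after another from sub-probability distributions. By lightness, each choice gives any single key mass at most $n^{-q-1}$. Therefore the tuples with a repeated key have total coefficient at most

$$\binom{2q}{2}n^{-q-1}\le n^{-q}.$$

Now take a tuple of distinct keys, and suppose that $p$ of the $y'_i$ lie in $C_\alpha$. The labels of the other $y'_i$ are known. Sum over the $n^p$ possible labels of these $p$ keys, and apply Lemma 6 to the $q+p$ keys of the tuple that lie in $C_\alpha$. All $q$ equalities hold with probability at most $n^p\cdot2n^{-q-p}=2n^{-q}$.

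It follows that $\mathbb E_\tau Z_{j,\alpha}^q\le3n^{-q}$. By Markov's inequality, conditionally on everything revealed earlier, $(j,\alpha)$ is bad with probability at most $3n^{-q/10}=3n^{-1000}$.

There are at most $Da$ pairs. With $\beta=\lceil(a+D)/200\rceil$, the probability that at least $\beta$ of them are bad is at most

$$\binom{Da}{\beta}(3n^{-1000})^\beta\le(1800D\,n^{-1000})^\beta\le n^{-800\beta}\le n^{-4(a+D)}.$$

The sum over all sketches is at most $\sum_{a\ge1}n^{2a-4(a+D)}\le u^{-2}$. ∎

### 3.3 Proof of Proposition 7

Fix $T$ satisfying Lemma 8. Suppose that some $S$ has $r\le M/n$ and $|S|>rn^{q+2}$. Let $X$ be uniform on $S$. All probabilities in this subsection are over $X$.

Let $\pi(\alpha)$ be the probability that $\alpha$ is a letter of $X$. Then $\sum_\alpha\pi(\alpha)=D+1$. Define a sketch $A$ as follows.

- Its letters are those with $\pi(\alpha)>0$.
- The level of $\alpha$ is $\operatorname{lev}(\alpha)=\lfloor\log(1/\pi(\alpha))\rfloor$.
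- The letter $(j,v,e)$ is marked if $\Pr[e_j(X)=e\mid v_{j-1}(X)=v]\ge n^{-0.8}$. The root is unmarked.

Every key of $S$ is alive at every step. For each $j$ and $v$, at most $n^{0.8}$ letters $(j,v,e)$ are marked.

**Step 1. In expectation, $X$ has at least $D/8$ marked letters.**

Consider the Markov walk from $0$ that, at step $j$ and vertex $v$, chooses label $e$ with probability $\Pr[e_j(X)=e\mid v_{j-1}(X)=v]$. By induction, its pair $(v_{j-1},e_j)$ has the same distribution as that of $X$. So its label sequence has Shannon entropy $\sum_jH(e_j(X)\mid v_{j-1}(X))$.

This walk stays in the sets $v_j(S)$, each of size at most $r\le M/n$. By Lemma 5, at most $u^{3/2}n^{2D/3}$ label sequences do so. Hence

$$\sum_jH(e_j(X)\mid v_{j-1}(X))\le\tfrac32w+\tfrac23Db\le0.7Db.$$

The $j$th term is at least $0.8b\cdot\Pr[\alpha_j(X)\text{ is unmarked}]$. Thus the expected number of steps with an unmarked letter is at most $7D/8$.

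**Step 2. In expectation, $X$ lies in a bad cell at no more than $D/32$ steps.**

For an integer $R\ge0$, let $A_R$ consist of the letters reachable from the root through letters of $A$ of level at most $R$. Give them their levels and marks from $A$. This is a sketch, since the root has level $0$.

A key is alive for $A_R$ exactly when it is alive for $A$ and its leader has level at most $R$. Every cell and every class has a single leader level. So the nonempty cells and classes for $A_R$ are exactly those for $A$ with leader level at most $R$.

We claim that the two sketches give the same weight $W_j$ to every key alive for $A_R$ at step $j$. This holds for $j=1$. If it holds at step $j$, then lightness and scores agree at that step. A key alive for $A_R$ at step $j+1$ has its $j$th letter in $A_R$, with the same mark in both sketches. It therefore wins step $j$ for both sketches or for neither. This proves the claim.

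Consequently, every bad pair of $A$ whose letter has level $R$ is also bad for $A_R$. By Lemma 8, there are at most $(|A_R|+D)/200$ such pairs. The cell of each contains $X$ with probability at most $\pi(\alpha)\le2^{-R}$. Moreover,

$$\sum_{R\ge0}2^{-R}|A_R|\le\sum_{\alpha\in A}2^{1-\operatorname{lev}(\alpha)}\le4\sum_\alpha\pi(\alpha)=4(D+1).$$

So the expectation in question is at most $(4(D+1)+2D)/200\le D/32$.

**Step 3. In expectation, $X$ fails to be light at no more than $D/32$ steps.**

At each step there are at most $Dr+1$ cells and at most $r(w+1)$ classes. Each cell or class has at most $n^{q+1}$ keys that carry more than an $n^{-q-1}$ fraction of its weight. The number of alive keys that are not light is therefore at most

$$(D+w+2)\,rn^{q+1}\le rn^{q+2}/32<|S|/32.$$

This proves Step 3.

By Steps 1–3, some $x\in S$ wins at least $D/8-2\cdot D/32=D/16$ steps. Hence

$$W_{D+1}(x)\ge n^{D/320}. \tag{3}$$

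**Step 4. The total weight grows by a factor of at most 3 per step.**

Fix $j$ and write $W=W_j(U)$. For a class $K$ and a label $e$, let $\omega(K,e)$ be the weight of the light keys $y\in K$ that have $e_j(y)=e$ and whose cell is not bad.

In every ordered pair of such keys, one of the two leaders is $\preceq$ the other. Comparing with (2) gives

$$\sum_{K,e}\frac{\omega(K,e)^2}{W_j(K)}\le2\sum_{C_\alpha\ne\emptyset\text{ not bad}}W_j(C_\alpha)\,Z_{j,\alpha}\le2n^{-0.9}W.$$

All keys of a class have the same vertex $v_{j-1}$. So for each class, at most $n^{0.8}$ labels give a marked letter. By Cauchy–Schwarz, the total weight of the winners is

$$\sum_{(K,e)\text{ marked}}\omega(K,e)\le\big(n^{0.8}W\big)^{1/2}\big(2n^{-0.9}W\big)^{1/2}=\sqrt2\,n^{-0.05}W.$$

Thus $W_{j+1}(U)\le(1+\sqrt2)W\le3W$.

**Conclusion.** Since $W_1(U)=u$, Step 4 and (3) give $n^{D/320}\le3^Du$. But $n^{1/640}\ge3$ for large $w$, and $n^{D/640}>u$ because $Db\ge2000w$. This is a contradiction. ∎

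## 4. Second layer: list recovery

Put $\delta=\varepsilon/2$. Then $n^{\delta D}\ge u^{500}$, and $2^D\le n^{\delta D/6}$ for large $w$.

Split $x$ into $\lceil w/b\rceil\le D$ pieces of at most $b$ bits, and append them to $(\alpha_1(x),\dots,\alpha_D(x))$. The resulting map is injective. Apply a fresh tabulation of it into $[n]^D=\mathbb F_2^{Db}$, obtaining labels $e'_1(x),\dots,e'_D(x)$. Let $v'_j(x)$ be the vertices of the walk with these labels, and define

$$f_j(x)=(v'_j(x),e'_j(x)).$$

**Proposition 9.** Fix a first layer satisfying Proposition 7. With probability at least $1-u^{-2}$, both of the following hold.

(a) Distinct keys $x,y$ have $f_j(x)=f_j(y)$ at fewer than $\delta D$ positions.

(b) For every $1\le a\le k$ and all sets $B_1,\dots,B_D\subseteq\mathbb F_2^m$ of size at most $a$, the set

$$Y(B)=\{y\in U:\ v'_j(y)\in B_j\text{ for at least }\delta D\text{ positions }j\}$$

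has at most $an^{q+3}$ elements.

*Proof.* (a) By the rank principle, $e'(x)$ and $e'(y)$ are independent and uniform. A union bound over pairs of keys and sets of positions gives failure probability at most $u^2\,2^Dn^{-\delta D}\le u^{-3}$.

(b) We may enlarge each $B_j$ to size exactly $a$. Suppose $|Y(B)|>an^{q+3}$. Since $an\le M/n$, Proposition 7 shows that $Y(B)$ has more than $an$ distinct first-layer letters at some position. So $Y(B)$ contains $an$ keys whose incidence vectors in the new tabulation are linearly independent.

Now fix the sets $B_j$ and any $an$ keys with linearly independent incidence vectors. By the rank principle, their label sequences $e'$ are independent and uniform. By Lemma 5, each of these keys lies in $Y(B)$ with probability at most

$$2^Du^{3/2}n^{-\delta D/3}\le u^{3/2}n^{-\delta D/6}\le u^{-80}.$$

There are at most $u^{an}$ choices of keys and at most $M^{aD}\le u^{an}$ choices of sets. The failure probability is therefore at most $\sum_{a\ge1}u^{-78an}\le u^{-3}$. ∎

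## 5. Third layer: lossless expansion

Fix $f$ satisfying Proposition 9 and write $\chi=\chi_f$. Take a fresh tabulation of $f$ whose output consists of $D$ blocks of $(q+5)b$ bits. Its $j$th block is $g_j(x)=\Lambda_j\chi(x)$, where $\Lambda_1,\dots,\Lambda_D$ are independent uniform linear maps. Define

$$\Gamma_j(x)=(f_j(x),g_j(x)).$$

**Proposition 10.** With probability at least $1-u^{-2}$, every nonempty set of at most $k$ keys contains a key with at most $\varepsilon D$ shared positions under $\Gamma$.

*Proof.* We define witnesses in terms of $f$ alone. We show that probably no witness is realized, and then that any counterexample would realize one.

**Witnesses.** Let $x_1,\dots,x_a$ be keys, with $1\le a\le k$. Put $B_j=\{v'_j(x_1),\dots,v'_j(x_a)\}$ and $Y=Y(B)$. By Proposition 9(b), $|Y|\le an^{q+3}$.

Call a pair $(j,y)$ *admissible* if $y\in Y$ and $f_j(y)=f_j(x_i)$ for some $i$. Using the least such $i$, define

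$$d(j,y)=\chi(x_i)+\chi(y).$$

A *witness* consists of $x_1,\dots,x_a$ and a set $Q$ of $\beta=\lceil a\delta D/4\rceil$ admissible pairs. We require that, for each $j$, the vectors $d(j,y)$ with $(j,y)\in Q$ be linearly independent. The witness is *realized* if $\Lambda_jd(j,y)=0$ for all $(j,y)\in Q$.

By the rank principle, a given witness is realized with probability $n^{-(q+5)\beta}$. For given $x_1,\dots,x_a$, the number of choices of $Q$ is at most

$$\binom{Dan^{q+3}}{\beta}\le\big(12n^{q+3}/\delta\big)^\beta\le n^{(q+4)\beta}.$$

So the probability that some witness is realized is at most

$$\sum_{a\ge1}u^an^{-a\delta D/4}\le\sum_{a\ge1}u^{-124a}\le u^{-2}.$$

**A counterexample realizes a witness.** Suppose that $1\le|S|\le k$ and every key of $S$ has more than $\varepsilon D=2\delta D$ shared positions.

Choose keys $x_1,x_2,\dots$ from $S$ greedily. Call position $j$ *fresh* for a candidate $x$ if $f_j(x)$ differs from $f_j(x_i)$ for every $x_i$ already chosen. Keep choosing keys with more than $(1-\delta)D$ fresh positions until none remains. This gives $x_1,\dots,x_a$ with $1\le a\le k$, and the stopping condition implies $S\subseteq Y$. From now on, freshness for $x_i$ refers to the moment it was chosen.

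Let $I_j$ be the set of indices $i$ for which position $j$ is both fresh and shared for $x_i$. Each $x_i$ has more than $\delta D$ such positions, so

$$\sum_j|I_j|\ge a\delta D. \tag{4}$$

For $i\in I_j$, choose $y_{ij}\in S\setminus\{x_i\}$ with $\Gamma_j(y_{ij})=\Gamma_j(x_i)$. The pair $(j,y_{ij})$ is admissible. By freshness, the index used to define $d(j,y_{ij})$ is $i$. Therefore

$$d(j,y_{ij})=\chi(x_i)+\chi(y_{ij})\qquad\text{and}\qquad\Lambda_jd(j,y_{ij})=0.$$

Fix $j$. By Proposition 9(a), the support of $d(j,y_{ij})$ contains at least $(1-2\delta)D\ge D/2$ coordinates $(l,f_l(x_i))$ with $l$ fresh for $x_i$. These sets of coordinates are disjoint for different $i$. So the supports of the vectors $d(j,y_{ij})$, $i\in I_j$, cover at least $|I_j|D/2$ coordinates.

A basis chosen from these vectors covers the same coordinates, and each vector has at most $2D$ ones. Their rank is therefore at least $|I_j|/4$.

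Choose such a basis for every $j$. By (4), the bases together supply at least $\beta$ admissible pairs. Any $\beta$ of them form a realized witness. ∎

## 6. Proofs of the main results

**Proof of Theorem 3.** Lemmas 5 and 6 and Propositions 7, 9 and 10 each fail with probability at most $u^{-2}$, given that the earlier ones hold. The total failure probability is at most $5u^{-2}\le1/u$.

Each layer performs $O(D)$ lookups and operations on strings of $O(w)$ bits. So $\Gamma$ is evaluated in worst-case time $O(D)$.

The function $\Phi$ takes space $O(n^{2q+2})$. All other tables together have $O(DMn)=O(kn^4)$ rows of $O(1)$ words. Preprocessing only fills tables with random bits. Finally,

$$D|\Psi|=DMn^{q+6}\le kn^{2q+2}.$$

The theorem follows with $C_0=2q+2$. ∎

**Proof of Theorem 1.** If $s\ge u$ or $w$ is bounded, store a fully random table. Otherwise put $C=7C_0$, $\varepsilon=1/2$ and $b=\lfloor\log(s/k)/C_0\rfloor$. Then $6\log w\le b\le w$ and $k2^{C_0b}\le s$.

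Sample $\Gamma$ by Theorem 3, and let $h$ be a tabulation of $\Gamma$ into $\mathbb F_2^w$. The space and preprocessing time are $O(s)$. The evaluation time is $O(D)=O(\log u/\log(s/k))$.

Suppose $\Gamma$ has the property in Theorem 3. Then the incidence matrix of every nonempty set of at most $k$ keys has a column with exactly one 1, so its rows do not sum to zero. Hence any $k$ distinct keys have linearly independent vectors $\chi_\Gamma(x)$. By the rank principle, $h$ is $k$-independent. ∎

**Proof of Corollary 2.** Let $s=u^{1/c}$, $\gamma=1/(8C)$ and $k=\lfloor s^\gamma\rfloor$.

If $s\ge w^{2C}$, then $s/k\ge\sqrt s\ge w^C$. Theorem 1 gives space $O(s)$ and time $O(c)$.

If $s<w^{2C}$, then $k\le w^{1/4}$ and $c>w/(2C\log w)$. Lemma 4 gives space $O(k^2)=O(s)$ and time $O(k^2)=O(\sqrt w)=O(c)$. ∎

The cubic bound of [5] remains in use, for example in [8, Appendix B]. Theorem 1 reduces that evaluation time to linear throughout its range of $s$.
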